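\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\p{\partial}
\def\e{\epsilon}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Exotic $\R^4$'s and scalar curvature]{Exotic $\R^4$'s and non-negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uncountably many exotic $\R^4$'s carry no complete metric of non-negative scalar curvature. More generally, if a contractible $4$-manifold has a complete metric whose scalar curvature is non-negative outside a compact set, then each of its compact subsets embeds smoothly in a rational homology $4$-sphere. We assume neither a positive lower bound for the scalar curvature nor bounded geometry.
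\end{abstract}
\maketitle

\section{Introduction}
We write $\kappa$ for the scalar curvature of a Riemannian manifold, and \emph{psc} for positive scalar curvature. On an open manifold, the conditions $\kappa\geq 1$ and $\kappa>0$ lead to different problems. A complete manifold of dimension at most seven with $\kappa\geq1$ is exhausted by compact domains whose boundaries admit psc metrics \cite{G2}. If $\kappa$ may decay, such an exhaustion need not exist, as the product of a paraboloid and a flat torus shows.

J.~Wang \cite{W1} proved that the Whitehead manifold has no complete metric with $\kappa\geq0$, and asked whether $\R^3$ is the only contractible $3$-manifold with a complete psc metric. After the partial results of \cite{W2,CLX,YaZ}, You and Zhang \cite{YZ} showed that it is.

In dimension four, Euclidean space has closer imitations. An \emph{exotic $\R^4$} is a smooth manifold homeomorphic, but not diffeomorphic, to $\R^4$. Chodosh, M\'aximo and Mukherjee \cite{CMM} found uncountably many with no complete metric satisfying $\kappa\geq1$. By \cite{WZ}, their result extends to sufficiently slow quadratic decay. This leaves the four-dimensional counterpart of the problem solved in \cite{W1}.

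\medskip
\noindent\textbf{Question:} \emph{Can the smooth structure of a manifold homeomorphic to $\R^4$ rule out every complete metric with $\kappa\geq0$?}
\medskip

Let us recall the classical example. The intersection form of $\mathbb{CP}^2\#9\overline{\mathbb{CP}}{}^2$ is isomorphic to $-E_8\oplus\langle-1\rangle\oplus\langle1\rangle$. By the work of Casson and Freedman \cite{Fr}, the last summand is carried by a topological sphere $S$ with a neighborhood that embeds smoothly in $\mathbb{CP}^2$, in such a way that
$$\cR:=\mathbb{CP}^2\setminus S$$
is homeomorphic to $\R^4$. Donaldson's theorem implies that $\cR$ is exotic.

\begin{theorem}\label{A}
The manifold $\cR$ has no complete metric whose scalar curvature is non-negative outside a compact set. The same holds for uncountably many pairwise non-diffeomorphic exotic $\R^4$'s.
\end{theorem}

In particular, these manifolds have no complete metric of non-negative Ricci curvature, and hence no complete Ricci-flat metric. Theorem \ref{A} comes from a restriction valid for all open oriented $4$-manifolds. We say that a compact set \emph{embeds} in $X$ if one of its neighborhoods embeds smoothly in $X$.

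\begin{theorem}\label{B}
Let $M$ be an open oriented $4$-manifold with a complete metric such that $\kappa\geq0$ outside a compact set. Then every compact subset of $M$ embeds in a closed oriented smooth $4$-manifold $X$ of signature zero with
$$b_2(X)\leq 2b_2(M).$$
If $M$ is spin, $X$ can be chosen spin. If $M$ is contractible, $X$ can be chosen to be a rational homology sphere.
\end{theorem}

For spin manifolds this bounds Taylor's invariant \cite{Tay} by $b_2(M)$. Taylor obtained the same bound for manifolds without $3$-handles, such as Stein surfaces. The next consequence was proved in \cite{CMM} for the condition $\kappa\geq1$.

\begin{corollary}\label{C}
The interior of any compact connected orientable topological $4$-manifold with non-empty boundary has a smooth structure for which no complete metric satisfies $\kappa\geq0$ outside a compact set.
\end{corollary}

For contractible $M$, one cannot conclude in Theorem \ref{B} that $M$ is homeomorphic to $\R^4$; see Appendix B. Our results do not decide the question for the small exotic $\R^4$'s, which embed in $\mathbb S^4$.

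\subsection{A topological property of open manifolds}
In an exhaustion of $\cR$, every $2$-cycle bounds at some later stage. However, new $2$-cycles always appear before all the old ones have died, and they cannot all be represented by disjoint spheres in the boundary. The following property excludes this behavior.

\begin{definition}\label{PN}
An open oriented $n$-manifold $M$ has \emph{Property $N$} if every compact subset lies in a compact domain $W$ whose boundary contains a compact $(n-1)$-dimensional submanifold $N$, possibly empty or with boundary, such that
\begin{enumerate}
\item the double of $N$ admits a psc metric;
\item the kernel of $H_{n-2}(W;\Z)\to H_{n-2}(M;\Z)$ is contained in the image of $H_{n-2}(N;\Z)$.
\end{enumerate}
\end{definition}

\subsection{The effect of non-negative scalar curvature}
Our main geometric result takes the place of the exhaustion with psc boundaries.

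\begin{theorem}\label{D}
Let $3\leq n\leq6$. An open oriented $n$-manifold which has a complete metric with $\kappa\geq0$ outside a compact set has Property $N$.
\end{theorem}

For $n=3$ this gives another proof of the theorem of You and Zhang on contractible $3$-manifolds (Remark \ref{three}).

\subsection{Rough idea of the proof}
Suppose for the moment that $\kappa>0$ and that $M$ is exhausted by strictly mean convex domains $X_j$. Given a compact domain $K$, change the geometry near $K$ so that $\p K$ becomes mean concave. Let $\Omega_j\subset X_j$ be the domain around $K$ bounded by the outermost minimal hypersurface. A covering argument shows that $H_{n-2}(\Omega_j)\to H_{n-2}(X_j)$ is injective. The $\Omega_j$ increase to a domain $\Omega$ with minimal boundary, and $H_{n-2}(\Omega)\to H_{n-2}(M)$ is injective.

If $\Omega$ is compact, we take $W=\Omega$. Otherwise we cut $\Omega$ along a compact stable hypersurface $N$ which meets $\p\Omega$ orthogonally. Every class created by the cut comes from $N$, and stability gives a psc metric on the double of $N$.

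\subsection{Main difficulties in the proof}
\subsubsection{Absence of barriers}
The given metric need not have a mean convex exhaustion. We replace the mean curvature $H$ by $H+\langle\xi,\nu\rangle$ for a vector field $\xi$, and $\kappa$ by $\kappa-2\dv\xi-|\xi|^2$. For gradient fields the latter is Perelman's weighted scalar curvature \cite{P1}. By allowing arbitrary fields, we can create a mean convex exhaustion and keep this curvature positive (Proposition \ref{drift}). The new mean curvature still changes sign with $\nu$, which is what the covering argument needs.

\subsubsection{Position of the cut}
The hypersurface $N$ must avoid the set where we changed the geometry, and $\kappa$ may be too small to force this. Here the convergence $\Omega_j\to\Omega$ helps. In the double of $\Omega$, the two copies of $\Omega_j$ are separated near $K$ by a very thin gap. Filling that part of the gap produces a barrier.

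\subsubsection{Lack of a variational structure}
The equation $H+\langle\xi,\nu\rangle=0$ is in general not variational. We solve it by the method developed for marginally trapped surfaces by Schoen--Yau \cite{SY}, Andersson--Metzger \cite{AM} and Eichmair \cite{E1,E2}. Section 4 and Appendix A adapt their work; we give proofs because our equation is different.

Other ideas are borrowed as well. The covering argument goes back to Lawson \cite{La}; see also \cite{EGP}. The alternative between minimal hypersurfaces and mean convex foliations was studied by Gromov \cite{G1} and Song \cite{So}. The functions in Lemma \ref{shield} are those used for $\mu$-bubbles \cite{G2,CL}, and the doubling is modeled on \cite{GL1}.

\subsection{Organization of the paper}
The first part is topological. Section 2 collects known facts, and Section 3 draws the consequences of Property $N$. The second part concerns hypersurfaces. We construct them in Section 4, study their topology in Section 5, and produce the barriers in Section 6. In Section 7 we prove the main theorems. Appendix A contains the existence proof, and Appendix B an example.

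\section{Background}
Open manifolds are connected, non-compact and without boundary. A \emph{domain} is a smooth submanifold of codimension zero which is closed as a subset; it need not be connected. Corners are rounded when convenient. Coefficients are in $\Z$ unless indicated.

\subsection{Large exotic $\R^4$'s}
We use two known results.

\begin{theorem}[{\cite{Fr,Do,Tau}; see \cite[\S9.4]{GS}}]\label{large}
There is a compact set $K_{\cR}\subset\cR$ which embeds in no closed oriented smooth $4$-manifold with $b_2=0$. The open subsets of $\cR$ which contain $K_{\cR}$ and are homeomorphic to $\R^4$ represent uncountably many diffeomorphism types.
\end{theorem}

\begin{theorem}[\cite{Tay}, using \cite{Fu}]\label{taylor}
For each $m$ there are an exotic $\R^4$, denoted $\cR_m$, and a compact set $K_m\subset\cR_m$ which embeds in no closed smooth spin $4$-manifold with signature zero and $b_2\leq m$.
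\end{theorem}

In both cases an embedding would allow one to cut and paste along a topological $3$-sphere. The result would be a closed smooth manifold violating the theorem of Donaldson \cite{Do} or that of Furuta \cite{Fu}. Neither theorem restricts the fundamental group.

\subsection{Compact $3$-manifolds}
\begin{lemma}\label{spheres}
Let $N$ be a compact orientable $3$-manifold whose double admits a psc metric. Then $H_2(N;\Q)$ is spanned by finitely many disjoint embedded spheres in $\Int N$.
\end{lemma}
\begin{proof}
We may assume that $N$ is connected. A closed orientable psc $3$-manifold is a connected sum of spherical space forms and copies of $\mathbb S^1\times\mathbb S^2$ \cite{GL2,P1,P2}, so its fundamental group is virtually free. Since $N$ is a retract of its double, $\pi_1(N)$ is virtually free.

By the prime decomposition, finitely many disjoint spheres cut $N$ into pieces, each obtained by removing balls from an irreducible manifold $P$. We include a parallel copy of each boundary sphere of $N$. If $\pi_1(P)$ is finite, then $H_2(P;\Q)=0$. Otherwise $P$ is aspherical by the sphere theorem, and $H_2(P;\Q)=0$ because $\pi_1(P)$ is virtually free. The claim follows from the Mayer--Vietoris sequence.
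\end{proof}

\subsection{Strict positivity}
\begin{lemma}\label{strict}
If an open manifold of dimension $n\geq3$ has a complete metric $g$ with $\kappa\geq0$ outside a compact set, then it has one with $\kappa>0$ outside a compact set.
\end{lemma}
\begin{proof}
Let $B$ be a small closed ball. Choose $f_i\geq0$ in $C_c^\infty(M\setminus B)$ such that the sets $\{f_i>0\}$ cover $M\setminus B$. Solve $-\Delta w=f_i$ with zero boundary values on $U\setminus B$, where $U$ runs through an exhaustion of $M$. The Dirichlet condition on $\p B$ bounds the energy independently of $U$. Hence the solutions are bounded on the support of $f_i$, and then everywhere by the maximum principle. They converge to a bounded solution $w_i\geq0$.

For small $c_i>0$, the sum $w=\sum c_iw_i$ is smooth and strictly superharmonic on $M\setminus B$. If $v\geq1$ is smooth and equals $1+w$ outside a compact set, then $v^{4/(n-2)}g$ is the required metric.
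\end{proof}

\section{Property $N$ and $4$-manifolds}

\begin{proposition}\label{top}
An open oriented $4$-manifold $M$ with Property $N$ satisfies the conclusions of Theorem \ref{B}.
\end{proposition}
\begin{proof}
Let $K$ be a compact connected domain. Choose $W$ and $N$ as in Definition \ref{PN}, with $K\subset\Int W$. Attach a $3$-handle to $W$ along each sphere given by Lemma \ref{spheres}, and call the result $W'$. Orientations and spin structures extend over $3$-handles. The space $H_2(W';\Q)$ is the quotient of $H_2(W;\Q)$ by the image of $H_2(N;\Q)$. This image contains the kernel of $H_2(W;\Q)\to H_2(M;\Q)$, so $b_2(W')\leq b_2(M)$.

Keep only the component of $W'$ which contains $K$, and let $X$ be its double. It has signature zero and is spin if $M$ is. Since $X$ retracts to $W'$,
$$H_2(X;\Q)\cong H_2(W';\Q)\oplus H_2(W',\p W';\Q).$$
By duality, $b_2(X)=2b_2(W')\leq2b_2(M)$.

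Suppose that $M$ is contractible, so that $b_2(X)=0$. Take $W$ so large that $K$ is contractible in $W$. The map $H_1(X;\Q)\to H_1(X,X\setminus K;\Q)$ is Poincar\'e dual to the restriction $H^3(X;\Q)\to H^3(K;\Q)$, which is zero. Thus $H_1(X;\Q)$ has a basis represented by disjoint embedded circles in $X\setminus K$. Surgery on one of them lowers $b_1$ and $b_3$ by one and raises the Euler characteristic by two, so it preserves $b_2$. After surgery on all of them we obtain a rational homology sphere containing $K$.
\end{proof}

\begin{remark}\label{three}
Let $M$ be a contractible $3$-manifold with Property $N$. Then $N$ consists of discs and spheres, so $H_1(W)=0$ and $\p W$ is a union of spheres. By van Kampen's theorem, $M$ is simply connected at infinity. The Poincar\'e conjecture and \cite{HP} give $M\cong\R^3$.
\end{remark}

\section{Stable hypersurfaces}
From now on, $3\leq n\leq6$.

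\subsection{Mean curvature with a drift}
Let $\xi$ be a smooth vector field and $h$ a smooth function on a Riemannian $n$-manifold. For a hypersurface $\Sigma$ with unit normal $\nu$, second fundamental form $\mathrm{II}$ and mean curvature $H=\dv_\Sigma\nu$, put
$$H_\xi:=H+\langle\xi,\nu\rangle,\qquad\theta:=H_\xi+h,\qquad\kappa_\xi:=\kappa-2\dv\xi-|\xi|^2.$$
The boundary of a domain always carries the outward normal. Reversing $\nu$ changes the sign of $H_\xi$. Under a normal variation $\varphi\nu$, the derivative of $\theta$ is
$$\mathcal L\varphi=-\Delta_\Sigma\varphi-\langle\xi^T,\nabla\varphi\rangle-q\varphi,\qquad q:=|\mathrm{II}|^2+\Ric(\nu,\nu)-\langle\nabla_\nu\xi,\nu\rangle-\p_\nu h,$$
where $\xi^T$ is the tangential part of $\xi$. We call $\Sigma$ \emph{stable} if
\begin{equation}\label{stab}
\int_\Sigma q\varphi^2\leq\int_\Sigma\big|\nabla\varphi-\tfrac12\varphi\,\xi^T\big|^2\qquad\text{for all }\varphi\in C_c^\infty(\Sigma).
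\end{equation}
The next lemma follows the argument of Galloway and Schoen \cite{GaS}.

\begin{lemma}\label{psc}
\textup{(1)} If $\mathcal Lv\geq0$ for some $v>0$, then $\Sigma$ is stable.

\textup{(2)} If $\Sigma$ is closed and stable, $\theta=0$, and $\kappa_\xi+h^2-2|\nabla h|>0$ along $\Sigma$, then $\Sigma$ admits a psc metric.
\end{lemma}
\begin{proof}
(1) With $y=\nabla\log v$ we have $q\leq-\dv_\Sigma y-|y|^2-\langle\xi^T,y\rangle$. Therefore
$$\int q\varphi^2\leq\int 2\big\langle\nabla\varphi-\tfrac12\varphi\xi^T,\varphi y\big\rangle-|\varphi y|^2\leq\int\big|\nabla\varphi-\tfrac12\varphi\xi^T\big|^2.$$

(2) Write $\xi_\nu=\langle\xi,\nu\rangle$. We have $\dv\xi=\langle\nabla_\nu\xi,\nu\rangle+\dv_\Sigma\xi^T+H\xi_\nu$, and $\theta=0$ gives $H^2+2H\xi_\nu=h^2-\xi_\nu^2$. By the Gauss equation,
$$2q=\kappa-2\dv\xi-\xi_\nu^2+h^2-2\p_\nu h-\kappa_\Sigma+|\mathrm{II}|^2+2\dv_\Sigma\xi^T.$$
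Insert this in \eqref{stab} and integrate the last term by parts. Since $2|\nabla\varphi+\frac12\varphi\xi^T|^2\leq4|\nabla\varphi|^2+\varphi^2|\xi^T|^2$, we get
$$\int_\Sigma(\kappa_\xi+h^2-2|\nabla h|)\varphi^2\leq\int_\Sigma4|\nabla\varphi|^2+\kappa_\Sigma\varphi^2.$$
If $n\geq4$, the conformal Laplacian of $\Sigma$ is therefore positive. If $n=3$, take $\varphi=1$ on each component and apply the Gauss--Bonnet theorem.
\end{proof}

\subsection{Trapped regions and horizons}
Let $X$ be a compact Riemannian $n$-manifold with data $(\xi,h)$. Divide the components of $\p X$ into two sets $\p_-X$ and $\p_+X$, possibly empty. A \emph{region} is a compact domain $A\subset X$ which contains a neighborhood of $\p_-X$ and misses $\p_+X$. We write $\p A$ for the part of its boundary in $\Int X$. A region is \emph{trapped} if $\theta<0$ on $\p A$. The perimeter of a set $E$ is denoted by $P(E)$.

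\begin{definition}
A region $\Omega$ is a \emph{horizon} if
\begin{enumerate}
\item[(H1)] $\theta=0$ on $\p\Omega$;
\item[(H2)] $\p\Omega$ is stable;
\item[(H3)] $P(\Omega\cap E)\leq P(E)+\int_{E\setminus\Omega}(|\xi|+|h|)$ for all $E\Subset\Int X$ of finite perimeter.
\end{enumerate}
\end{definition}

Condition (H3) implies that adding a set $E$ to $\Omega$ lowers the perimeter by at most $\int_E(|\xi|+|h|)$. All three conditions pass to a component of $\Omega$.

\begin{proposition}\label{exist}
Suppose that $\theta>0$ on $\p_+X$. Every trapped region $A$ lies in the interior of a horizon.

Moreover, given $\eta>0$ and a neighborhood $U$ of $A$, there is $u\in C^\infty(X)$, positive near $\p_+X$, such that $Z:=\nabla u/\sqrt{1+|\nabla u|^2}$ has the following properties:
\begin{enumerate}
\item $\dv Z+\langle\xi,Z\rangle+h\leq0$ on $\{u\leq0\}\setminus U$;
\item $\{u\leq-1\}$ is a region containing $A$ in its interior, and on its boundary $|\theta|<\eta$ and $|Z-\nu|<\eta$.
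\end{enumerate}
\end{proposition}

The proof is in Appendix A. We also need the following form of a lemma of Kriele and Hayward \cite{KH}.

\begin{lemma}\label{union}
Let $A_1,A_2$ be regions with $\theta<0$ on $\p A_1\setminus\Int A_2$ and on $\p A_2\setminus\Int A_1$. Then $A_1\cup A_2$ lies in a trapped region.
\end{lemma}
\begin{proof}
After slightly enlarging $A_2$, we may assume that the boundaries are transverse. Write $A_i=\{f_i\leq0\}$ with $0$ a regular value of $f_i$, and put $f=-m^{-1}\log(e^{-mf_1}+e^{-mf_2})$. Then $\{f\leq0\}\supset A_1\cup A_2$. On $\{f=0\}$ the numbers $\lambda_i=e^{-mf_i}$ add up to $1$, and
$$df=\lambda_1df_1+\lambda_2df_2,\qquad\nabla^2f=\lambda_1\nabla^2f_1+\lambda_2\nabla^2f_2-m\lambda_1\lambda_2(df_1-df_2)^2.$$
By symmetry, consider a point where $\lambda_2\leq\frac12$. For large $m$ it is close to $\p A_1\setminus\Int A_2$, so the level set of $f_1$ through it has $\theta\leq-c<0$. Near $\p A_1\cap\p A_2$, transversality shows that $df\neq0$ and that $df_1-df_2$ has a component of definite size along $\{f=0\}$. There the hypersurface $\{f=0\}$ has $\theta\leq-c+C\lambda_2-c'm\lambda_2$, with $c'>0$ and $C$ independent of $m$. Elsewhere $\lambda_2$ is exponentially small in $m$. In both cases $\theta<0$ for large $m$.
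\end{proof}

\subsection{Limit hypersurfaces}
\begin{lemma}\label{limit}
Let $\Omega_i$ be domains in a Riemannian $n$-manifold without boundary, and let $\e_i\to0$. Suppose that on each precompact open set, $\Omega_i$ satisfies \textup{(H1)--(H3)} for the data $(\xi,h+\e_i)$ when $i$ is large.
\begin{enumerate}
\item If the $\Omega_i$ increase, then $\bigcup\Int\Omega_i$ is the interior of a domain $\Omega$.
\item If the $\Omega_i$ decrease, are compact and connected, and contain a fixed non-empty open set, and if $h=0$, then $\Omega:=\bigcap\Omega_i$ is a connected domain.
\end{enumerate}
In both cases $\p\Omega_i\to\p\Omega$ smoothly with multiplicity one on compact sets, and $\Omega$ satisfies \textup{(H1)--(H3)} for $(\xi,h)$.
\end{lemma}
\begin{proof}
Condition (H3) gives $\operatorname{Area}(\p\Omega_i\cap B_r)\leq Cr^{n-1}$ for small balls in a compact set. The second fundamental forms are locally uniformly bounded. Otherwise, point selection and rescaling would produce a complete non-flat two-sided minimal hypersurface in $\R^n$ with Euclidean area growth. It would be stable in the usual sense, because the terms involving $\xi$ and $h$ scale away. For $n\leq6$ this contradicts the theorem of Schoen, Simon and Yau \cite{SSY}. Schauder estimates bound all higher derivatives.

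Thus, along a subsequence, $\p\Omega_i$ consists near any limit point $p$ of finitely many disjoint graphs, which converge smoothly to graphs through $p$. The layers between them belong alternately to $\Omega_i$ and to its complement. Over a disc of radius $r$ about $p$, each layer has thickness at most $Cr^2+o(1)$. Adding such a piece of a complementary layer to $\Omega_i$ would lower the perimeter by at least $cr^{n-1}-Cr^n-o(1)$, whereas its volume is at most $Cr^{n+1}+o(1)$. For small $r$ this contradicts (H3). So there is either one graph, or there are two and $\Omega_i$ is locally the layer between them.

We exclude the second possibility. In case (1) the thickness of the layer does not decrease with $i$, so it cannot tend to zero at $p$. In case (2) the two limit graphs solve the same equation $H_\xi=0$, whichever normal is used. By the strong maximum principle they coincide near $p$. The set of such points $p$ is then open and closed in the connected set $\bigcap\Omega_i$. It contains no interior point of $\bigcap\Omega_i$, so it is empty.

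By monotonicity the whole sequence converges. Conditions (H1) and (H2) pass to smooth limits, and (H3) passes to the limit by lower semicontinuity of the perimeter.
\end{proof}

\begin{proposition}\label{max}
Suppose that $\theta>0$ on $\p_+X$ and that there is a non-empty trapped region. Then the closure of the union of all trapped regions is a horizon. It is the smooth limit of an increasing sequence of trapped regions.
\end{proposition}

We call it the \emph{maximal horizon}. It is invariant under every isometry of $X$ which preserves $\xi$, $h$ and $\p_\pm X$.

\begin{proof}
A collar of $\p_+X$ is foliated by hypersurfaces with $\theta>0$. By the maximum principle, no trapped region meets it. Each trapped region lies in the interior of another one, so countably many trapped regions $A_i$ have the same union as all of them.

We construct trapped regions $\Omega_i$ inductively, starting with $\Omega_0=A_1$. By Lemma \ref{union}, $\Omega_{i-1}\cup A_i$ lies in a trapped region. This region is still trapped for $(\xi,h+\e_i)$ if $0<\e_i<1/i$ is small. Proposition \ref{exist} encloses it in a horizon $\Omega_i$ for $(\xi,h+\e_i)$. For the original data, $\theta=-\e_i$ on $\p\Omega_i$, so $\Omega_i$ is trapped. Now apply Lemma \ref{limit}(1) in $\Int X$.
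\end{proof}

\section{Topological property of horizons}
No curvature hypothesis is made in this section.

\begin{theorem}\label{hull}
Let $X$ be compact and oriented, with $\p_+X=\p X$ and $H_\xi>0$ on $\p X$. Let $K$ be a non-empty connected region with $H_\xi<0$ on $\p K$. There is a connected horizon $\Omega\supset K$ for the data $(\xi,0)$ such that
\begin{enumerate}
\item $\Omega$ contains every connected region $A\supset K$ with $H_\xi\leq0$ on $\p A$;
\item $H_{n-2}(\Omega)\to H_{n-2}(X)$ is injective.
\end{enumerate}
\end{theorem}
\begin{proof}
For $0<\e<\min_{\p X}H_\xi$, let $\Omega^\e$ be the maximal horizon for $(\xi,-\e)$. It contains every region with $H_\xi<\e$ on its boundary. By Proposition \ref{max}, there is such a region $A$ for which $\Omega^\e\setminus\Int A$ is a thin collar. Put $E=X\setminus\Int\Omega^\e$ and $E'=X\setminus\Int A$.

Every component of $E$ meets $\p X$. Otherwise we could add the corresponding component of $E'$ to $A$, and obtain a region with $H_\xi<\e$ which is not contained in $\Omega^\e$.

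\medskip
\noindent\textbf{Claim:} $H^1(E,\p X;\Z/2)=0$.
\medskip

A class in this group is a double cover of $E$ with a trivialization over $\p X$. Extend it over the collar to a cover $p:\tilde E\to E'$, and lift the metric and $\xi$. Write $p^{-1}(\p X)=\p'\sqcup\p''$ according to the trivialization. Suppose that the class is not zero. Then some component of $\tilde E$ meets both $\p'$ and $\p''$, for otherwise the components meeting $\p'$ would form a section extending the trivialization. Hence there is a path $\gamma$ from $\p'$ to $\p''$ in $p^{-1}(X\setminus\Omega^\e)$.

Choose $0<\e'<\e''<\e$ with $H_\xi<\e'$ on $\p A$. First take
$$\p_-\tilde E=p^{-1}(\p A)\cup\p'',\qquad\p_+\tilde E=\p'.$$
For the normal pointing into $\tilde E$ we have $H_\xi<0$ on $\p''$. So a thin collar of $\p_-\tilde E$ is trapped for $(\xi,-\e')$. Proposition \ref{exist} gives a closed hypersurface $S\subset\Int\tilde E$ with $H_\xi=\e'$ which separates $\p'$ from $\p''$. In particular, $S$ meets $\gamma$.

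Next take
$$\p_-\tilde E=p^{-1}(\p A),\qquad\p_+\tilde E=\p'\cup\p''.$$
For the two normals of $S$, the values of $H_\xi$ are $\pm\e'$. Therefore the union of a thin collar of $\p_-\tilde E$ and a thin tubular neighborhood of $S$ is trapped for $(\xi,-\e'')$. The maximal horizon for these data contains $S$ and is invariant under the deck involution. Its image under $p$, together with $A$, is a region in $X$ with $H_\xi=\e''<\e$ on its boundary. It follows that $p(S)\subset\Omega^\e$. Then $S$ misses $\gamma$, a contradiction. This proves the claim.

The group $H^1(E,\p X;\Z)$ is free of finite rank, so it vanishes as well. By excision and Lefschetz duality,
$$H_{n-1}(X,\Omega^\e)\cong H_{n-1}(E,\p\Omega^\e)\cong H^1(E,\p X)=0.$$
Thus $H_{n-2}(\Omega^\e)\to H_{n-2}(X)$ is injective. The same is true of the component $\Omega_0^\e$ of $\Omega^\e$ which contains $K$.

As $\e\downarrow0$, the $\Omega_0^\e$ decrease. By Lemma \ref{limit}(2) they converge smoothly to a connected horizon $\Omega$. For small $\e$ the inclusion $\Omega\subset\Omega_0^\e$ is a homotopy equivalence, which gives (2). A region as in (1) lies in every $\Omega_0^\e$, hence in $\Omega$.
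\end{proof}

\section{Positive scalar curvature and mean convex exhaustions}
Let $(M,g)$ be a complete open $n$-manifold. Fix a smooth proper function $\rho:M\to[0,\infty)$ with $|\nabla\rho|\leq1$.

\begin{lemma}\label{shield}
Let $K'$ be compact and let $\sigma$ be a positive continuous function on $M\setminus K'$. Let $\chi:M\to[0,1]$ be smooth, zero near $K'$ and equal to $1$ outside a compact set. For all large $L$, the function $h_L:=2\chi/(L-\rho)$ satisfies
$$\sigma+h_L^2-2|\nabla h_L|>0\qquad\text{on }\{\rho<L\}\setminus K'.$$
\end{lemma}
\begin{proof}
Where $\chi\in\{0,1\}$ we have $\nabla\chi=0$ and $2|\nabla h_L|\leq h_L^2$. The closure of $\{0<\chi<1\}$ is a compact subset of $M\setminus K'$, and on it $\nabla h_L\to0$ uniformly as $L\to\infty$.
\end{proof}

If $L$ is a regular value of $\rho$, the nearby level sets have bounded mean curvature. Hence $H+h_L>0$ on $\{\rho=L'\}$ for all $L'<L$ close to $L$.

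\begin{proposition}\label{drift}
Let $K'\subset M$ be compact, with $\kappa>0$ on $M\setminus K'$. There are a smooth vector field $\xi$ vanishing near $K'$ and an exhaustion of $M$ by compact domains $X_j\supset K'$ such that
$$\kappa_\xi>0\ \text{ on }M\setminus K',\qquad H_\xi>0\ \text{ on every }\p X_j.$$
\end{proposition}
\begin{proof}
We first construct one domain $X_1$, with $K'\subset\Int X_1$, and a field $\xi_1$ with compact support. Enlarging $K'$, we may assume that it is a domain and that $\kappa>0$ on $M\setminus\Int K'$.

Lemma \ref{shield} gives a compact domain $X$ and a smooth function $h\geq0$ on $X$ which vanishes on an open neighborhood $U$ of $K'$. For some $\e>0$ they satisfy
\begin{equation}\label{margin}
H+h>\e\ \text{ on }\p X,\qquad\kappa+h^2-2|\nabla h|-2\e h>0\ \text{ on }X\setminus\Int K'.
\end{equation}
Choose $f\geq0$ in $C_c^\infty(U)$ with $f>H$ on $\p K'$. Then $K'$ is trapped for the data $(0,h-f-\e)$. Let $u$ and $Z$ be given by Proposition \ref{exist}, and put $X_1=\{u\leq-1\}$. If $\eta$ is small, then on $\p X_1$
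$$H+h\langle Z,\nu\rangle\geq f+\e-\eta-\eta h>0.$$

Let $\beta:\R\to[0,1]$ be smooth and non-increasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Define
$$\xi_1:=\beta(u)\,h\,Z.$$
This field vanishes on $U$ and near $\p X$, and we extend it by zero. We have just seen that $H_{\xi_1}>0$ on $\p X_1$. On $\{u\leq0\}\setminus U$ we have $\dv Z\leq-h+\e$. Since $|Z|\leq1$ and $\beta'(u)\langle\nabla u,Z\rangle\leq0$,
$$\dv\xi_1\leq\beta(u)\big(|\nabla h|-h^2+\e h\big),\qquad|\xi_1|^2\leq\beta(u)h^2.$$
With \eqref{margin}, this gives on $X\setminus K'$
$$\kappa_{\xi_1}\geq(1-\beta(u))\kappa+\beta(u)\big(\kappa+h^2-2|\nabla h|-2\e h\big)>0.$$

Now repeat the construction. At step $j$, replace $K'$ by a compact set containing $X_{j-1}$, $\{\rho\leq j\}$ and the supports of $\xi_1,\dots,\xi_{j-1}$. The supports of the $\xi_j$ are disjoint and locally finite, and $\p X_j$ meets only that of $\xi_j$. So $\xi=\sum_j\xi_j$ has the required properties.
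\end{proof}

\section{The proof of the main theorems}

\subsection{Proof of Theorem \ref{D}}
By Lemma \ref{strict}, we may assume that $\kappa>0$ outside a compact set. Let $K$ be a compact connected domain whose interior contains this set and the compact set that we want to enclose. Add to the field of Proposition \ref{drift} a field supported near $\p K$. We obtain a vector field $\xi$, a compact set $K_1\supset K$ and an exhaustion $\{X_j\}$ with
$$H_\xi<0\ \text{ on }\p K,\qquad H_\xi>0\ \text{ on }\p X_j,\qquad\kappa_\xi>0\ \text{ on }M\setminus\Int K_1.$$

\medskip
\noindent\emph{\textbf{Step 1}: The limit domain.}
\medskip

Let $\Omega_j\subset X_j$ be given by Theorem \ref{hull}. Part (1) of that theorem shows that $\Omega_j\subset\Omega_{j+1}$. By Lemma \ref{limit}(1), $\bigcup\Int\Omega_j$ is the interior of a domain $\Omega\subset M$. Its boundary $Y$, possibly empty, satisfies $H_\xi=0$.

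An $(n-2)$-cycle in $\Int\Omega$ which bounds in $M$ lies in $\Omega_j$ and bounds in $X_j$ for large $j$. It therefore bounds in $\Omega_j$. Hence
\begin{equation}\label{inj}
H_{n-2}(\Omega)\to H_{n-2}(M)\quad\text{is injective.}
\end{equation}
If $\Omega$ is compact, take $W=\Omega$ and $N=\emptyset$. Assume from now on that it is not.

\medskip
\noindent\emph{\textbf{Step 2}: The double.}
\medskip

Let $t\geq0$ be the distance from $Y$ in $\Omega$. In Fermi coordinates $(y,t)$, write $g=dt^2+g_t$ and $\xi=\xi^T+a\,\p_t$. Let $D\supset\Omega$ be the double of $\Omega$, with coordinates $(y,s)$, $|s|=t$, near $Y$.

For $\delta>0$, define $r(s)$ by $r(s)=|s|$ for $|s|\geq\delta$ and $r'(s)=\tanh\tan(\pi s/2\delta)$ for $|s|<\delta$. This function is smooth, even and positive, and
$$|r'|\leq1,\qquad r''\geq\delta^{-1}(1-r'^2).$$
Put
$$\hat g=ds^2+g_{r(s)},\qquad\hat\xi=\xi^T+r'a\,\p_s,\qquad F(y,s)=(y,r(s)),$$
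where $\xi^T$ and $a$ are evaluated at $F(y,s)$. For $|s|\geq\delta$ these agree with the doubled metric, the doubled field and the folding map $F_0:D\to\Omega$. So on any given compact subset of $D$ and for small $\delta$, we obtain smooth data $\hat g,\hat\xi$ and a smooth $1$-Lipschitz map $F$ to $\Omega$. They are invariant under the reflection of $D$. As $\delta\to0$, $F$ tends uniformly to $F_0$, while $\hat\xi$ and the Christoffel symbols of $\hat g$ remain bounded.

The scalar curvature of $dt^2+g_t$ is $\kappa_{g_t}+2\p_tH-H^2-|\mathrm{II}|^2$, where $H$ refers to the normal $-\p_t$. Also $\dv\xi=\dv_{g_t}\xi^T+\p_ta-Ha$. Applying the same formulas to $\hat g$ and $\hat\xi$ gives
\begin{equation}\label{double}
\hat\kappa_{\hat\xi}\geq\kappa_\xi\circ F+2r''\,(H-a)\circ F-C(1-r'^2),
\end{equation}
with $C$ independent of $\delta$ on compact sets. Here $H-a$ is the value of $H_\xi$ on the level sets of $t$.

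\medskip
\noindent\emph{\textbf{Step 3}: A barrier around $K_1$.}
\medskip

Choose a regular value $c>1+\max_{K_1}\rho$ of $\rho|_Y$. Near $Y$, consider
$$\Phi(y,s)=\rho(y)-\lambda s^2.$$
Let $\lambda$ be large. At the points of $\{\Phi=c\}$ with $|s|\leq\lambda^{-2}$, the norm $|\nabla\Phi|$ is bounded above and away from zero, $ds(\nu)=O(\lambda^{-1})$, and $\nabla^2\Phi=-2\lambda\,ds^2+O(1)$. These bounds are uniform in $\lambda$ and in small $\delta$. We can therefore fix $\lambda$ so that $H_{\hat\xi}\leq-1$ at these points for all small $\delta$.

Let $B\subset D$ be a compact domain which contains $F_0^{-1}(K_1)$ in its interior and agrees with $\{\Phi\leq c\}$ in a neighborhood of $Y$. Then $H_{\hat\xi}\leq-1$ on $\p B$ outside a compact subset of $D\setminus Y$ which does not depend on $\delta$. Since $\Int\Omega=\bigcup\Int\Omega_j$, we can fix $j$ so that this subset lies in the interior of $\hat\Omega_j:=F_0^{-1}(\Omega_j)$.

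By the strong maximum principle, each component of $\p\Omega_j$ is either a component of $Y$ or disjoint from $Y$. Hence $\hat\Omega_j$ is a compact domain in $D$ whose boundary misses $Y$. For small $\delta$ we have
\begin{equation}\label{barrier}
H_{\hat\xi}=0\ \text{ on }\p\hat\Omega_j,\qquad H_{\hat\xi}\leq-\tfrac12\ \text{ on }\p B\setminus\Int\hat\Omega_j.
\end{equation}

\medskip
\noindent\emph{\textbf{Step 4}: The cut.}
\medskip

Apply Lemma \ref{shield} with $K'=K_1\cup\Omega_j\cup F_0(B)$ and $\sigma=\kappa_\xi/2$. It gives functions $h_L$ for all $L\geq L_0$. We work over the compact set $Q=\{\rho\leq L_0+2\}$.

Add to $\xi$ a small positive multiple of a compactly supported field which equals $\nu$ on $Y\cap Q$ and vanishes on $\p\Omega_j\setminus Y$. If the multiple is small, \eqref{barrier} still holds, and $\kappa_\xi\geq\sigma$ on $Q\setminus\Int K_1$, where $\sigma$ keeps its previous value. Now $H_\xi>0$ on $Y\cap Q$. By \eqref{double}, we can fix $\delta$ so small that $\hat\kappa_{\hat\xi}\geq\kappa_\xi\circ F$ over $Q$. We also require that $F^{-1}(K_1)\subset\Int B$ and that $h_L\circ F$ vanish on $B\cup\hat\Omega_j$.

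Choose a regular value $L\in[L_0,L_0+1]$ of $\rho\circ F$. Put $\hat X=\{\rho\circ F\leq L'\}$ with $L'<L$ close to $L$, and then $\hat h=h_L\circ F-\e$ with $\e>0$ small. For the data $(\hat\xi,\hat h)$ on the compact manifold $\hat X$, we have
\begin{equation}\label{final}
\theta>0\ \text{ on }\p\hat X,\qquad\hat\kappa_{\hat\xi}+\hat h^2-2|\nabla\hat h|>0\ \text{ on }\hat X\setminus\Int B.
\end{equation}

By \eqref{barrier} and Lemma \ref{union}, $B\cup\hat\Omega_j$ lies in a trapped region. Let $\hat W\supset B$ be the maximal horizon. Its boundary admits a psc metric, by \eqref{final} and Lemma \ref{psc}(2). Since $\hat W$ is invariant under the reflection, its outward normal is tangent to $Y$ at every point of $\p\hat W\cap Y$. Thus $\p\hat W$ is transverse to $Y$. Define
$$W:=\hat W\cap\Omega,\qquad N:=\p\hat W\cap\Omega.$$
Then $W$ is a compact domain with corners which contains $K$, and the double of $N$ is $\p\hat W$.

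Finally, let $z\in H_{n-2}(W)$ vanish in $M$. By \eqref{inj} it vanishes in $\Omega$. The Mayer--Vietoris sequence of $\Omega=W\cup_N\overline{\Omega\setminus W}$ shows that $z$ comes from $H_{n-2}(N)$. So $M$ has Property $N$. \qed

\subsection{Proofs of Theorems \ref{A} and \ref{B}}
Theorem \ref{B} follows from Theorem \ref{D} and Proposition \ref{top}. Suppose that an open set $M\subset\cR$, homeomorphic to $\R^4$ and containing $K_\cR$, had a complete metric with $\kappa\geq0$ outside a compact set. By Theorem \ref{B}, $K_\cR$ would embed in a rational homology sphere. Both assertions of Theorem \ref{A} now follow from Theorem \ref{large}. \qed

\subsection{Proof of Corollary \ref{C}}
The interior $M_0$ is smoothable \cite{Q}. Let $\cR_\infty=\cR_1\natural\cR_2\natural\cdots$ be the infinite end sum of the manifolds in Theorem \ref{taylor}. Let $M$ be the end sum of $M_0$ and $\cR_\infty$ at some end $e$. Then $M$ is homeomorphic to $M_0$; see \cite[\S9.4]{GS} and \cite{Tay}. Every neighborhood of $e$ contains $K_m$ for all large $m$.

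The end $e$ has a neighborhood $V$ homeomorphic to $\Sigma\times\R$, with $\Sigma$ a closed orientable $3$-manifold. Thus $V$ is spin. Cut $V$ along a closed smooth hypersurface which separates its two ends, and let $V_+$ be the piece containing $e$. The Mayer--Vietoris sequence gives $b_2(V_+)<\infty$. Every closed spin $3$-manifold is a spin boundary, so we can cap off $\p V_+$ and obtain an open spin manifold $M'$ with $b_2(M')<\infty$.

A complete metric on $M$ with $\kappa\geq0$ outside a compact set would give such a metric on $M'$. By Theorem \ref{B}, each $K_m$ with $m$ large would then embed in a closed spin manifold with signature zero and $b_2\leq2b_2(M')$. This contradicts Theorem \ref{taylor}. \qed

\section*{Appendix A}
We prove Proposition \ref{exist}. We use the following standard fact; see \cite[Appendix A]{E1} and \cite[Part III]{Ma}. A set is \emph{$\Lambda$-minimizing} if every compactly supported modification lowers its perimeter by at most $\Lambda$ times the volume of the symmetric difference.

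\medskip
\noindent$(\ast)$ \emph{In a Riemannian manifold of dimension at most seven, every sequence of $\Lambda$-minimizing sets subconverges to a $\Lambda$-minimizing set. The boundaries are embedded $C^{1,\alpha}$ hypersurfaces, and they converge locally in $C^{1,\alpha}$ with multiplicity one.}

\medskip
\noindent\textbf{Step 1}: A regularized equation.
\medskip

Embed $X$ isometrically in a closed $n$-manifold $\bar X$, and extend $\xi$ and $h$. Let $b=h+k$, where the smooth function $k$ is chosen in Step 2. For $\tau>0$, consider on $\bar X$ the equation
\begin{equation}\tag{A.1}\label{jang}
\dv Z_u+\langle\xi,Z_u\rangle+b=\tau u,\qquad Z_u:=\nabla u/\sqrt{1+|\nabla u|^2}.
\end{equation}
The maximum principle gives $\tau|u|\leq\max|b|$. Differentiate \eqref{jang} in the direction $\nabla u$ at a maximum point of $|\nabla u|^2$. There $\nabla^2u(\nabla u,\cdot)=0$, and commuting derivatives gives
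$$\tau|\nabla u|^2\leq(|\Ric|+|\nabla\xi|+|\nabla b|)\,|\nabla u|.$$
For fixed $\tau$ the equation is thus uniformly elliptic, and the usual H\"older and Schauder estimates apply \cite{GT}. The linearization is invertible since $\tau>0$. The continuity method, with $b$ replaced by $sb$ for $s\in[0,1]$, yields a smooth solution $u_\tau$.

There is also a local estimate. For small $r$,
\begin{equation}\tag{A.2}\label{local}
\inf_{B_r(p)}b-C_r\leq\tau u_\tau(p)\leq\sup_{B_r(p)}b+C_r,
\end{equation}
where $C_r$ depends only on $r$, $\xi$ and the metric. Indeed, put $w=-\sqrt{r^2-d(p,\cdot)^2}$. Then $\dv Z_w$ is bounded, and $u_\tau-w$ attains its maximum at an interior point $p'$ of $B_r(p)$. The equation gives $\tau u_\tau(p')\leq b(p')+C_r$, and $u_\tau(p)\leq u_\tau(p')$. The lower bound is symmetric.

\medskip
\noindent\textbf{Step 2}: Barriers.
\medskip

Let $d_-$ and $d_+$ be the distances to $A$ and to $\p_+X$. Choose $c,\delta>0$ so that the sets $\{0<d_\pm\leq2\delta\}\cap X$ are disjoint collars, and $\{d_-\leq2\delta\}\cap X\subset U$. We may assume that in these collars $\theta<-2c$ on the level sets of $d_-$, for the normal $\nabla d_-$, and $\theta>2c$ on those of $d_+$, for the normal $-\nabla d_+$.

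For any $k$ supported where $\min(d_-,d_+)<\delta/2$, \eqref{local} gives $\tau|u_\tau|\leq C_0$ on $\{d_\pm=\delta\}\cap X$, with $C_0>0$ independent of $k$. Put $\lambda=(C_0+c)/\delta$ and $\mu=c/(2\lambda)<\delta/2$. Take $k=k_+-k_-$, where $k_\pm\geq0$ is supported in $\{d_\pm<\mu\}$. If $k_\pm$ is large enough on $\{d_\pm\leq\mu/2\}$, then \eqref{local} gives $\tau u_\tau\leq-c$ on $A$ and $\tau u_\tau\geq c$ on $\p_+X$.

Let $w=(\lambda d_--c)/\tau$ on the collar $\{0<d_-\leq\delta\}\cap X$. The field $Z_w$ is a constant multiple of $\nabla d_-$, and the constant tends to $1$ as $\tau\to0$. For small $\tau$, therefore,
$$\dv Z_w+\langle\xi,Z_w\rangle+b\leq-c\leq\tau w.$$
Since $u_\tau\leq w$ on the boundary of the collar, the maximum principle gives $u_\tau\leq w$ throughout. The other collar is treated in the same way. We conclude that, in $X$,
\begin{equation}\tag{A.3}\label{blow}
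\tau u_\tau\leq-c/2\ \text{ on }\{d_-\leq\mu\},\qquad\tau u_\tau\geq c/2\ \text{ on }\{d_+\leq\mu\}.
\end{equation}

\medskip
\noindent\textbf{Step 3}: The limit.
\medskip

Pull $\xi$ and $b$ back to $\bar X\times\R$, and let $G_\tau=\{(x,t):t\geq u_\tau(x)\}$. Put $v=(1+|\nabla u_\tau|^2)^{-1/2}$. The unit field $V=Z_{u_\tau}-v\,\p_t$ restricts to the outward normal of $\p G_\tau$. Its divergence
$$\dv V=\tau u_\tau-b-\langle\xi,Z_{u_\tau}\rangle$$
is bounded independently of $\tau$. By the divergence theorem, the $G_\tau$ are $\Lambda$-minimizing for a fixed $\Lambda$. For the data $(\xi,b)$, their boundaries satisfy $\theta=\tau t$.

By $(\ast)$ and elliptic regularity, a sequence of the $G_\tau$ with $\tau\to0$ converges smoothly to a set $G$ whose boundary has $\theta=0$. The upward translates of $G$ decrease, and for the same reason they converge smoothly to a cylinder. Let $\Omega\times\R$ be its part over $X$. By \eqref{blow}, $\Omega$ is a region which contains $\{d_-\leq\mu\}\cap X$ and misses $\{d_+<\mu\}$. So $k$ vanishes near $\p\Omega$, and (H1) holds.

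Vertical translations preserve $\theta$. Along $\p G_\tau$, the field $-\p_t$ has normal component $v$, and its tangential part $T$ satisfies $T(t)=v^2-1$. Hence $\mathcal Lv=-T(\theta)=\tau(1-v^2)\geq0$. By Lemma \ref{psc}(1), $\p G_\tau$ is stable. Inequality \eqref{stab} passes to the limit $\p\Omega\times\R$. Test it with $\varphi(x)\psi(t/\ell)$, where $\psi$ has compact support, and let $\ell\to\infty$. This gives (H2).

Let $E\subset\bar X\times[-\ell,\ell]$ have finite perimeter. On $E\setminus G_\tau$ we have $u_\tau\geq-\ell$, so $-\dv V\leq\tau\ell+|b|+|\xi|$. The divergence theorem on $E\setminus G_\tau$ gives
$$P(G_\tau\cap E)\leq P(E)+\int_{E\setminus G_\tau}(\tau\ell+|b|+|\xi|).$$
By lower semicontinuity, the same inequality without the term $\tau\ell$ holds for $G$ and for the cylinder. Applying it to long products, we obtain (H3) for all sets $E\Subset\Int X$ which miss $\{d_+<\mu\}$. For a general $E$, remove $\{d_+<\mu\}$ from it. This does not change the left side of (H3). By the divergence theorem it does not increase the right side, because $H\geq-|\xi|-|h|$ on the level sets of $d_+$. So $\Omega$ is a horizon.

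Finally, choose $\ell>1$ large, and then $\tau$ small in our sequence. Near height $-\ell$, the graph of $u_\tau$ over $X$ is as close to $\p\Omega\times\R$ in $C^2$ as we wish. Thus $u=u_\tau+\ell-1$ has property (2). On $\{u\leq0\}\setminus U$ we have $u_\tau\leq0$, and $k=0$ by \eqref{blow}. So (1) follows from \eqref{jang}. \qed

\section*{Appendix B}
We show that a contractible $4$-manifold with a complete psc metric need not be homeomorphic to $\R^4$. The example is the complement of the continuum of Case and Chamberlin \cite{CC}. It is conformally flat; see \cite{De} for a study of contractible manifolds in that class.

We choose figure-eight graphs $\Gamma_k\subset\mathbb S^4$ and regular neighborhoods $T_k$ of them, with $T_k\subset\Int T_{k-1}$. The two loops of $\Gamma_k$ represent $[a,b]$ and $[a^2,b^2]$ in $\pi_1(T_{k-1})=\langle a,b\rangle$. The inclusions are injective on $\pi_1$ and zero on $H_1$. Let $M=\mathbb S^4\setminus\bigcap T_k$. It is simply connected by general position and acyclic by Alexander duality, hence contractible. Every $\p T_k$ contains a loop which is essential in $T_0$, so $M$ is not simply connected at infinity.

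Let $\mathcal G$ be the Green operator of the conformal Laplacian of the round metric $g_0$. Let $\mu_k$ be the multiple of the length measure on $\Gamma_k$ with mass $2^{-k}$. Near $\Gamma_k$ we have $\mathcal G\mu_k\geq c_k/d(\cdot,\Gamma_k)$. We can thus choose $T_k$ so thin that $\int_\gamma\mathcal G\mu_k\geq2$ for each path $\gamma$ from $\p T_{k-1}$ to $\p T_k$. Replace $\mu_k$ by a smooth measure of the same mass in $T_k$, keeping these integrals at least $1$. Then $w=1+\sum_{k\geq1}\mathcal G\mu_k$ is smooth on $M$, and $w^2g_0$ is a complete psc metric.

\end{document}
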